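\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[mathscr]{eucal}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Not}[equation]{Notation}

\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\Ext}{\Lambda^{+}}
\newcommand{\Mot}{\mathrm{Mot}^{\mathrm{loc}}}
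\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}

\title{Motivic smashing frames are not spatial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every field, the motivic stable homotopy category and Voevodsky's category of motives, with the exponential characteristic inverted, have non-spatial frames of smashing ideals. So does the category of localizing motives.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The smashing ideals of a rigidly-compactly generated tensor triangulated (`tt') category $\cat T$ form a frame $\Sm(\cat T)$, by a theorem of Balmer, Krause, and Stevenson \cite{BKS}. Balchin and Stevenson \cite{BS} proposed its space of points, the \emph{smashing spectrum}, as a replacement for the Balmer spectrum in situations where the telescope conjecture fails. The open subsets of this space classify the smashing ideals precisely when $\Sm(\cat T)$ is spatial.

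Barthel and Heard \cite{BH} have recently shown that spatiality can fail. Their examples are derived categories of the nil-Cantor rings, a family of non-noetherian rings with a single prime ideal. This leaves open whether the smashing spectrum does its job for the basic categories of homotopy theory and algebraic geometry. We show that it does not for the motivic stable homotopy category $\SH(k)$, for Voevodsky's category $\DM(k)$, and for the category $\Mot$ of localizing motives of Blumberg, Gepner, and Tabuada.

\begin{MainThm}\label{main:A}
Let $k$ be any field, $e$ its exponential characteristic, and $p\neq e$ a prime. None of the categories
\[
\SH(k)[1/e],\qquad \DM(k;\bbZ[1/e]),\qquad \DM(k;\bbF_p),\qquad \Mot
\]
has a spatial frame of smashing ideals.
\end{MainThm}

In particular, $\Sm(\SH(\bbC))$ and $\Sm(\SH(\bbQ))$ are not the frames of open subsets of any topological space.

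The proof has a formal part, which turns non-spatiality into a question about algebraic cycles, and an arithmetic part, which answers that question. The formal part concerns \emph{diamond systems}. To produce one, start with a morphism, factor it in two ways, factor each of the four resulting morphisms in two ways, and continue indefinitely. Two morphisms of the system are \emph{parallel} if they descend from the two different factorizations of a common ancestor. The system is \emph{non-degenerate} if the initial morphism lies outside the tensor ideal generated by the tensor products of parallel morphisms. Non-degeneracy can be tested in a \emph{weight heart} (Definition~\ref{def:heart}), such as the Chow motives inside $\DM$. This gives the following criterion (Theorem~\ref{thm:criterion}).

\begin{MainThm}\label{main:B}
Let $F\colon\cat T\to\cat U$ be a geometric functor between rigidly-compactly generated tt-categories, and let $\cat C\subseteq\cat U$ be a weight heart. If $F$ carries some diamond system in $\cat T^c$ to a non-degenerate diamond system in $\cat C$, then $\Sm(\cat T)$ is not spatial.
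\end{MainThm}

In a commutative ring, factorizations can be adjoined freely. Among motives they have to be found, and non-degeneracy then has to be checked against all algebraic correspondences. We find them among abelian varieties. A homomorphism $A\to B$ is factored through a quotient $(A\times B\times Y)/G$, where $G$ is a finite $p$-group and $Y$ is an auxiliary abelian variety whose Galois representation is independent of all those used before. The group $G$ is positioned so that the Tate module of the quotient degenerates in two opposite ways along a cocharacter of the monodromy group. Cycle classes are fixed by this cocharacter, so they stay integral in both degenerations. This forces enough divisibility by $p$ to prove the following (Proposition~\ref{prop:chow}).

\begin{MainThm}\label{main:C}
Let $k_0$ be a prime field and $p$ a prime invertible in $k_0$. There is a diamond system of homomorphisms of abelian varieties over $k_0$ whose reduced motives form a non-degenerate diamond system in $\Chow(\Omega;\bbF_p)$, for every algebraically closed field $\Omega\supseteq k_0$.
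\end{MainThm}

It follows that the telescope conjecture fails badly for motives over every field, including finite and algebraically closed ones: $\DM(k;\bbF_p)$ contains continuum many smashing ideals which all have the same compact objects (Corollary~\ref{cor:telescope}).

\subsection{Attributions}
The way we rule out points, by placing each generator of an idempotent ideal inside two idempotent ideals with negligible product, is taken from \cite[Section~5]{BH}. Theorem~\ref{main:B} is a many-object version of that argument, in which the products need only be controlled after applying a functor. The passage from idempotent ideals of morphisms to smashing subcategories is due to Krause \cite{Kra}. For the role of infinitely factorizable morphisms in representation theory, see \cite{Sto}. Weight structures and the objects of Lemma~\ref{lem:heart-object} come from Bondarko's work \cite{Bon10,Bon11}. The main new ingredient is the construction in Sections~\ref{sec:tate} and~\ref{sec:abelian}.

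\section{Frames of smashing ideals}

\subsection{Conventions}
A \emph{big tt-category} is the homotopy category $\cat T$ of a rigidly-compactly generated presentably symmetric monoidal stable $\infty$-category. Its subcategory of compact objects is denoted $\cat T^c$. A \emph{geometric functor} is one induced by a colimit-preserving symmetric monoidal functor. It preserves compact objects and has a right adjoint.

A localizing tensor ideal $\cat S$ is \emph{smashing} if it is the kernel of a Bousfield localization whose class $\cat S^\perp$ of local objects is closed under coproducts. In this case $\cat S={}^\perp(\cat S^\perp)$. The localization and colocalization are given by tensoring with an idempotent algebra $f_{\cat S}$ and with an object $e_{\cat S}\in\cat S$, respectively \cite{BF}. In the frame $\Sm(\cat T)$, finite meets are intersections, and the join of a family is the localizing subcategory it generates \cite[Theorem~5.5]{BKS}.

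The description by idempotent algebras defines a frame $\Sm(\cat T)$ for every presentably symmetric monoidal stable $\infty$-category, functorially in $\cat T$ \cite{Aok23}. This generality is needed only for $\Mot$, which is not compactly generated \cite{Ram}.

\subsection{Inseparable pairs}
An element $P\neq 1$ of a frame is \emph{prime} if $x\wedge y\le P$ implies $x\le P$ or $y\le P$. Primes correspond to points, that is, to frame homomorphisms to $\{0<1\}$. A frame is \emph{spatial} if for all $x\nleq y$ there is a prime above $y$ but not above $x$. Subframes and intervals of spatial frames are spatial.

\begin{Def}
A pair $\cat K\subsetneq\cat K'$ of smashing ideals is \emph{inseparable} if every prime of $\Sm(\cat T)$ containing $\cat K$ also contains $\cat K'$.
\end{Def}

Thus $\Sm(\cat T)$ is non-spatial if and only if it has an inseparable pair.

\begin{Lem}\label{lem:inseparable}
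Let $\cat K\subsetneq\cat K'$ be an inseparable pair in a big tt-category. Then there are at least $2^{\aleph_0}$ smashing ideals between $\cat K$ and $\cat K'$, and they all contain the same compact objects.
\end{Lem}

\begin{proof}
Let $\cat K<\cat S\le\cat K'$. The interval $(\cat K,\cat S]$ contains two elements with meet $\cat K$. Otherwise, sending $\cat R$ to $1$ exactly when $\cat R\wedge\cat S\nleq\cat K$ would define a point separating $\cat K$ from $\cat K'$. Iterating, we find $\cat S_1,\cat S_2,\ldots$ in $(\cat K,\cat K']$ with pairwise meets $\cat K$. By distributivity, distinct non-empty subfamilies have distinct joins.

Suppose that a compact object $c$ lies in $\cat K'$ but not in $\cat K$. We have $c\in\cat S$ if and only if $c\to c\otimes f_{\cat S}$ is zero, and the idempotent algebra of a directed join is the colimit of the idempotent algebras of its members. By compactness and Zorn's lemma, there is a smashing ideal $\cat P\supseteq\cat K$ maximal with $c\notin\cat P$. It is prime: if $\cat R_1\cap\cat R_2\subseteq\cat P$ with $\cat R_1,\cat R_2\nsubseteq\cat P$, then $c\in(\cat P\vee\cat R_1)\cap(\cat P\vee\cat R_2)=\cat P$. This contradicts inseparability.
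\end{proof}

\begin{Rem}\label{rem:history}
The spatiality problem was posed in \cite{BS}. Aoki \cite{Aok24} showed that every frame occurs as a smashing frame if rigid-compact generation is dropped, and the first published rigidly-compactly generated counterexamples are those of \cite{BH}. For the category of spectra the problem is open, and Liang \cite{Lia} has reduced it to the $T(n)$-local categories.

On the motivic side, Balmer spectra have been computed for various categories of Tate and Artin motives; see for example \cite{Gal,BG,SS}. For the full categories even the Balmer spectrum is unknown, though many of its points have been constructed; see \cite{DV} and the references there. Our argument needs no information about it.
\end{Rem}

\section{Diamond systems and smashing localizations}

\subsection{Idempotent ideals of morphisms}
A \emph{tensor ideal of morphisms} in an additive tensor category is a two-sided additive ideal which is stable under tensoring with objects. It is \emph{idempotent} if each of its members is a sum of composites of two members. By passing through a direct sum, one can then write each member as a single composite.

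Let $\cat T$ be a big tt-category and $\fJ$ a tensor ideal of morphisms in $\cat T^c$. We say that a morphism $f$ \emph{annihilates} $X\in\cat T$ if $\Hom(f,X)=0$. We write $\fJ^\perp$ for the class of objects annihilated by all of $\fJ$. A \emph{$\fJ$-telescope} is the homotopy colimit of a sequence $c_0\to c_1\to\cdots$ of morphisms in $\fJ$. Let $\cat S(\fJ)$ be the localizing subcategory generated by the $\fJ$-telescopes. The next lemma is a form of a result of Krause \cite{Kra}.

\begin{Lem}\label{lem:krause}
If $\fJ$ is idempotent, then $\cat S(\fJ)$ is a smashing ideal and $\cat S(\fJ)^\perp=\fJ^\perp$.
\end{Lem}

\begin{proof}
Up to isomorphism the $\fJ$-telescopes form a set, which is stable under tensoring with compact objects and in particular under shifts. Hence $\cat S(\fJ)$ is a tensor ideal and is the kernel of a Bousfield localization. The Milnor sequence gives $\fJ^\perp\subseteq\cat S(\fJ)^\perp$.

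Conversely, let $f_0\colon c_0\to d$ lie in $\fJ$. Recursively write $f_n=f_{n+1}\circ g_n$ with $f_{n+1},g_n\in\fJ$. Then $f_0$ factors through the telescope of the $g_n$, so it annihilates every object of $\cat S(\fJ)^\perp$. Finally, $\fJ^\perp$ is closed under coproducts, by compactness.
\end{proof}

\begin{Lem}\label{lem:meet}
Let $\fJ_1$ and $\fJ_2$ be idempotent. If $X$ is annihilated by $g_1\otimes g_2$ for all $g_1\in\fJ_1$ and $g_2\in\fJ_2$, then $X\in(\cat S(\fJ_1)\cap\cat S(\fJ_2))^\perp$.
\end{Lem}

\begin{proof}
An object $Z$ of the intersection satisfies $Z\simeq e_{\cat S(\fJ_1)}\otimes Z$. It therefore lies in the localizing subcategory generated by the objects $t_1\otimes t_2$, where $t_i$ is a $\fJ_i$-telescope. By cofinality of the diagonal, $t_1\otimes t_2$ is the homotopy colimit of a sequence of morphisms of the form $g_1\otimes g_2$. Now apply the Milnor sequence.
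\end{proof}

\subsection{Diamond systems}
Let $W$ be the set of finite words in the four letters $a_1,b_1,a_2,b_2$, including the empty word $\varnothing$. For $w\in W$ and $i\in\{1,2\}$, let $W(w,i)$ be the set of words beginning with $wa_i$ or with $wb_i$.

\begin{Def}\label{def:words}
A pair of words $(u,u')$ is \emph{parallel} if $u\in W(w,1)$ and $u'\in W(w,2)$ for some $w$. It is \emph{compatible} if there is no $(w,i)$ such that one of the two words begins with $wa_i$ and the other with $wb_i$.
\end{Def}

Parallel pairs are compatible. A compatible pair remains compatible if either word is replaced by an initial segment.

\begin{Def}
A \emph{diamond system} in a category is a family of morphisms $(f_w)_{w\in W}$ which fit, for every $w$, into a commutative diagram
\[
\begin{tikzcd}[row sep=small,column sep=large]
& C_{w,1}\ar[dr,"f_{wb_1}"] & \\
\bullet\ar[ur,"f_{wa_1}"]\ar[dr,"f_{wa_2}"']\ar[rr,"f_w"] && \bullet\\
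& C_{w,2}\ar[ur,"f_{wb_2}"'] &
\end{tikzcd}
\]
A diamond system in an additive tensor category is \emph{non-degenerate} if $f_\varnothing$ does not belong to the tensor ideal generated by the morphisms $f_u\otimes f_{u'}$ with $(u,u')$ parallel.
\end{Def}

\begin{Exa}\label{exa:nilcantor}
Let $\mathbb B$ be the free Boolean algebra on generators $x_{w,i}$. Put $y_\varnothing=1$, $y_{wa_i}=y_w\wedge x_{w,i}$ and $y_{wb_i}=y_w\wedge\neg x_{w,i}$. The nil-Cantor ring of \cite{BH} has a basis $(e_y)_{y\in\mathbb B}$, where $e_ye_z$ equals $e_{y\vee z}$ if $y\wedge z=0$ and is zero otherwise. The elements $f_w=e_{y_w}$ form a diamond system of endomorphisms of the free module of rank one. We have $f_uf_{u'}=0$ exactly when $(u,u')$ is compatible, so this system is non-degenerate.
\end{Exa}

\subsection{A criterion for non-spatiality}

\begin{Def}\label{def:heart}
A \emph{weight heart} in a big tt-category $\cat U$ is a full additive subcategory $\cat C\subseteq\cat U^c$ with the following properties:
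\begin{enumerate}
\item it contains the unit and is closed under tensor products and duals;
\item it generates $\cat U$ as a localizing subcategory;
\item $\Hom(c,\Sigma^nc')=0$ for all $c,c'\in\cat C$ and $n>0$.
\end{enumerate}
\end{Def}

\begin{Lem}[{cf.\ \cite[Section~4.5]{Bon10}}]\label{lem:heart-object}
Let $\cat C\subseteq\cat U$ be a weight heart, $\fK$ an ideal of morphisms in $\cat C$, and $d\in\cat C$. There is an object $X\in\cat U$ such that, naturally in $c\in\cat C$,
\[
\Hom(c,X)\cong\Hom(c,d)/\fK(c,d)\qquad\text{and}\qquad\Hom(\Sigma^nc,X)=0\ \text{ for }n\neq0.
\]
\end{Lem}

\begin{proof}
We may assume that $\cat C$ is small. Let $X_0$ be the cone of $\bigoplus c\to d$, where the sum runs over all morphisms $c\to d$ in $\fK$. By compactness and property~(3), the groups $\Hom(\Sigma^nc,X_0)$ are as required for $n\le0$. For $m\geq1$, let $X_m$ be the cone of $\bigoplus\Sigma^mc\to X_{m-1}$, where the sum runs over all morphisms $\Sigma^mc\to X_{m-1}$ with $c\in\cat C$. This step kills $\Hom(\Sigma^mc,-)$ and does not change $\Hom(\Sigma^nc,-)$ for $n<m$. Take $X$ to be the homotopy colimit of the $X_m$.
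\end{proof}

\begin{Thm}\label{thm:criterion}
Let $F\colon\cat T\to\cat U$ be a geometric functor between big tt-categories and $\cat C\subseteq\cat U$ a weight heart. Let $(f_w)$ be a diamond system in $\cat T^c$ such that $(Ff_w)$ is a non-degenerate diamond system in $\cat C$. Then $\Sm(\cat T)$ is not spatial.
\end{Thm}

\begin{proof}
Let $\fJ$ be the tensor ideal of $\cat T^c$ generated by all the $f_u$, and let $\fJ_{w,i}\subseteq\fJ$ be the one generated by the $f_u$ with $u\in W(w,i)$. These ideals are idempotent, since $f_u=f_{ub_1}\circ f_{ua_1}$. Moreover, $f_w$ lies in both $\fJ_{w,1}$ and $\fJ_{w,2}$. Put
\[
\cat K\coloneqq\bigvee_{w\in W}\bigl(\cat S(\fJ_{w,1})\cap\cat S(\fJ_{w,2})\bigr)\ \subseteq\ \cat K'\coloneqq\cat S(\fJ).
\]
We show that this is an inseparable pair.

Let $\cat P\supseteq\cat K$ be prime. For each $w$, it contains $\cat S(\fJ_{w,i})$ for some $i$. By Lemma~\ref{lem:krause}, the tensor ideal generated by $f_w$ then annihilates $\cat P^\perp$. Since this holds for all $w$, we get $\cat P^\perp\subseteq\fJ^\perp$, and so $\cat K'\subseteq\cat P$.

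It remains to prove that $\cat K\neq\cat K'$. Let $\fK$ be the tensor ideal of $\cat C$ generated by the $Ff_u\otimes Ff_{u'}$ with $(u,u')$ parallel. Let $d$ be the target of $Ff_\varnothing$, and let $X$ be given by Lemma~\ref{lem:heart-object}. Consider the class $\cat Z$ of objects $Z\in\cat U^c$ such that
\begin{equation}\label{eq:annihilate}
Ff_u\otimes Ff_{u'}\otimes\Sigma^nZ\ \text{ annihilates }X\text{ for all parallel }(u,u')\text{ and all }n\in\bbZ.
\end{equation}
It contains $\cat C$ by the choice of $X$, and it is closed under shifts and summands.

We claim that $\cat Z$ is also closed under extensions. Let $Z'\to Z\to Z''$ be a triangle with $Z',Z''\in\cat Z$, and let $(u,u')$ be parallel. Then $Ff_u\otimes Ff_{u'}$ is a composite
\[
c\xrightarrow{\ \alpha\ }c'\xrightarrow{\ \beta\ }c'',
\]
where $\alpha$ and $\beta$ are the morphisms attached to the parallel pairs $(ua_1,u'a_1)$ and $(ub_1,u'b_1)$. Given $\xi\colon c''\otimes Z\to X$, the morphism $\xi\circ(\beta\otimes Z)$ vanishes on $c'\otimes Z'$. It therefore factors through $c'\otimes Z''$, and so its composite with $\alpha\otimes Z$ is zero. This proves the claim, and hence $\cat Z=\cat U^c$.

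Let $X'\in\cat T$ be the image of $X$ under the right adjoint of $F$. By \eqref{eq:annihilate}, it is annihilated by $g_1\otimes g_2$ whenever $g_1\in\fJ_{w,1}$ and $g_2\in\fJ_{w,2}$. Lemma~\ref{lem:meet} gives $X'\in\cat K^\perp$. On the other hand, $\Hom(f_\varnothing,X')\cong\Hom(Ff_\varnothing,X)$ sends the class of $\id_d$ to the class of $Ff_\varnothing$ modulo $\fK$. This class is nonzero by non-degeneracy. Hence $X'\notin\fJ^\perp=(\cat K')^\perp$.
\end{proof}

\section{Preliminaries on Tate modules}\label{sec:tate}

From now on we fix a prime field $k_0$, with absolute Galois group $\Gamma=\Gal(\bar k_0/k_0)$, and a prime $p$ invertible in $k_0$. Abelian varieties and their homomorphisms are defined over $k_0$ unless stated otherwise. We write $TA$ for the $p$-adic Tate module of $A$ and put $VA=TA\otimes\bbQ_p$, so that $VA/TA=A[p^\infty](\bar k_0)$. A homomorphism and the map it induces on $V$ are denoted by the same letter.

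\subsection{Tate vectors}
A \emph{lattice} is a $\bbZ_p$-lattice of full rank in a finite-dimensional $\bbQ_p$-vector space. Lattices in representations of $\Gamma$ are not assumed to be $\Gamma$-stable.

\begin{Def}
A vector in a $\bbQ_p$-representation of $\Gamma$ is a \emph{Tate vector} if it is a sum of vectors on each of which some open subgroup of $\Gamma$ acts through an integral power of the cyclotomic character. If $L\subseteq V$ and $L'\subseteq V'$ are lattices in representations, a \emph{Tate map} $L\to L'$ is a $\bbZ_p$-linear map which is a Tate vector of $\Hom(V,V')$.
\end{Def}

Equivariant linear maps carry Tate vectors to Tate vectors.

\begin{Def}
Let $\cat A$ be a finite set of abelian varieties. A \emph{tensor construction over $\cat A$} is an expression $H(L)$ built from a variable lattice $L$ and the fixed lattices $TA$, $A\in\cat A$, by means of direct sums, tensor products, duals, and exterior powers. The variable may occur several times.
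\end{Def}

If $L$ is a lattice in $V$, then $H(L)$ is a lattice in a vector space $H(V)$ which does not depend on $L$. An element $u\in\GL(V)$ induces an automorphism $H(u)$ of $H(V)$, and $H(uL)=H(u)H(L)$. A $\bbZ$-grading of $V$ induces one of $H(V)$, where the fixed lattices are placed in degree zero.

\begin{Lem}\label{lem:degeneration}
Let $L$ be a graded lattice in a $\bbZ$-graded space $V$. Let $u\in\GL(V)$ be such that $u-1$ strictly raises degrees, or strictly lowers degrees. Then every element of degree zero in $H(uL)$ lies in $H(L)$.
\end{Lem}

\begin{proof}
The condition on $u$ is inherited by inverses and is preserved by each of the four operations, so it holds for $H(u)^{-1}$. Hence an element $h\in H(uL)$ of degree zero is the degree zero component of $H(u)^{-1}h\in H(L)$. As $H(L)$ is graded, it contains this component.
\end{proof}

\subsection{Independent abelian varieties}
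The following proposition supplies the auxiliary abelian varieties mentioned in the introduction.

\begin{Prop}\label{prop:supply}
Let $B$ be an abelian variety, and let $G$ be a finite commutative \'etale group scheme over $k_0$ killed by $p^2$. There are an abelian variety $Y$, an embedding $\iota\colon G\hookrightarrow Y$, and a decomposition of $\bbZ_p$-modules $TY=T^+\oplus T^-$ such that, with $V^\pm=T^\pm\otimes\bbQ_p$:
\begin{enumerate}
\item $\iota(G(\bar k_0))\subseteq V^+/T^+$;
\item for every open subgroup $\Gamma'\subseteq\Gamma$, the Zariski closure of the image of $\Gamma'$ in $\GL(VB\oplus VY)$ contains the elements
\[
\chi(s)=\id_{VB}\oplus s\cdot\id_{V^+}\oplus s^{-1}\cdot\id_{V^-},\qquad s\in\bbQ_p^\times.
\]
\end{enumerate}
\end{Prop}

\begin{proof}
It suffices to find a finite extension $K/k_0$, an elliptic curve $E$ over $K$, a cyclic $K$-subgroup $D\subseteq E$ of order $p^2$, and decompositions $T(E^\sigma)=T^+_\sigma\oplus T^-_\sigma$ into rank one summands, indexed by the embeddings $\sigma\colon K\to\bar k_0$, with the following two properties: $D^\sigma=p^{-2}T_\sigma^+/T_\sigma^+$, and (2) holds with $\bigoplus_\sigma V(E^\sigma)$ in place of $VY$.

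Indeed, given these data, choose a finite extension $K'/K$ over which $G$ and $D$ are constant, and an embedding $G_{K'}\hookrightarrow D_{K'}^m$ for some $m\geq 1$. By adjunction this gives an embedding $\iota$ of $G$ into the Weil restriction $Y=\Res_{K'/k_0}(E_{K'}^m)$. Over $\bar k_0$, the variety $Y$ is a product of copies of the curves $E^\sigma$, and $\iota$ lands in the corresponding product of the groups $D^\sigma$. Let $T^\pm$ be the corresponding sum of copies of the $T^\pm_\sigma$. Then (1) and (2) hold.

In verifying (2) we may shrink $\Gamma'$, so we assume that it fixes all conjugates of $K$.

\smallskip\noindent\emph{The case $k_0=\bbF_e$.}
Let $N\subseteq\bar\bbQ_p$ be the number field generated by the Frobenius eigenvalues of $B$. There are infinitely many imaginary quadratic fields in which both $e$ and $p$ split. Choose one, $F$, which does not embed in $N$. By Deuring's theory \cite{Deu}, there is an ordinary elliptic curve $E$ over a finite extension $K$ of $\bbF_e$ with $\operatorname{End}_K(E)=\mathcal O_F$. Since $E$ is ordinary, its Frobenius endomorphism $\pi$ satisfies $\bbQ(\pi^n)=F$ for all $n\neq0$. The decomposition $\mathcal O_F\otimes\bbZ_p=\bbZ_p\times\bbZ_p$ gives $T(E^\sigma)=T_\sigma^+\oplus T^-_\sigma$. We take $D=E[\mathfrak p^2]$, where $\mathfrak p$ is the prime of $F$ corresponding to the summands $T^+_\sigma$.

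The Frobenius element $\varphi\in\Gamma$ of $K$ acts semisimply on $VB$, with eigenvalues in $N$. It acts on $T^\pm_\sigma$ through the two images $\pi_\pm\in\bbQ_p$ of $\pi$, and $\pi_+\pi_-=|K|$. The group $\Gamma'$ contains $\varphi^n$ for some $n\geq1$. The Zariski closure of the group generated by $\varphi^n$ consists of the diagonal matrices which satisfy all multiplicative relations among the eigenvalues of $\varphi^n$. Such a relation has the form $\pi_+^{nr}\pi_-^{nr'}\lambda=1$ with $\lambda\in N$. It implies $\pi_+^{n(r-r')}\in N$, and hence $r=r'$. Therefore $\chi(s)$ satisfies the relation as well.

\smallskip\noindent\emph{The case $k_0=\bbQ$.}
We use the modular curve $X=X_1(p^2)$; see \cite{DR}. It has a smooth proper model over $\bbZ[1/p]$ and a rational cusp $c$. Since $p^2\geq4$, its non-cuspidal points over a field classify elliptic curves with a point of order $p^2$. By Riemann--Roch, there is a function $v\in\bbQ(X)$ with a simple zero at $c$ and no zero at any other cusp. Choose a prime $q\neq p$ so large that:
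\begin{itemize}
\item $B$ has good reduction at $q$;
\item $v$ extends to a finite morphism $X_{\bbZ_q}\to\mathbb P^1_{\bbZ_q}$ which is \'etale along $c$;
\item $v$ does not vanish at the reduction of any other cusp.
\end{itemize}
By Hensel's lemma, exactly one point $P\in X(\bar\bbQ_q)$ with $v(P)=q$ reduces to a cusp, and $P$ is not itself a cusp. So $P$ is the only point of this fibre with non-integral $j$-invariant. Let $K=\bbQ(P)\subseteq\bar\bbQ_q$, a number field. Let $E/K$ be the elliptic curve classified by $P$, and let $D$ be generated by its marked point. Choose any decompositions $T(E^\sigma)=T^+_\sigma\oplus T^-_\sigma$ with $D^\sigma=p^{-2}T_\sigma^+/T^+_\sigma$.

Fix $\sigma\colon K\to\bar\bbQ$, and choose an embedding $\bar\bbQ\to\bar\bbQ_q$ whose composite with $\sigma$ is the inclusion of $K$. Distinct embeddings of $K$ carry $P$ to distinct points of the fibre $v=q$. Hence, at the chosen place, $E^\sigma$ has potentially multiplicative reduction, while $E^\tau$ has potentially good reduction for $\tau\neq\sigma$. A small open subgroup of the inertia group therefore acts on $V(E^\sigma)$ through an infinite unipotent group, and it acts trivially on $VB$ and on the other $V(E^\tau)$.

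Let $\mathbf N\subseteq\GL(V(E^\sigma))$ be the subgroup of those elements of the Zariski closure of $\Gamma'$ which act trivially on all other summands. We have just seen that $\mathbf N$ contains a non-trivial unipotent element. The curve $E^\sigma$ has non-integral $j$-invariant, so it has no complex multiplication. By Serre's theorem \cite[Chapter~IV]{Ser}, the image of $\Gamma'$ in $\GL(V(E^\sigma))$ is open, hence Zariski dense. This image normalizes $\mathbf N$, so $\mathbf N$ is normal and contains $\SL(V(E^\sigma))$. Thus the Zariski closure of $\Gamma'$ contains $\{\id_{VB}\}\times\prod_\sigma\SL(V(E^\sigma))$, and in particular it contains $\chi(s)$.
\end{proof}

\section{Diamonds of abelian varieties}\label{sec:abelian}

\subsection{Construction}
We first factor isogenies, and then arbitrary homomorphisms.

\begin{Prop}\label{prop:isogeny}
Let $\cat A$ be a finite set of abelian varieties, and let $\theta\colon A\to A'$ be an isogeny whose kernel is killed by $p^2$. Then $\theta$ has a factorization
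\[
A\xrightarrow{\ i\ }C\xrightarrow{\ j\ }A'
\]
with $i$ a closed immersion and with the following property. Write $VC=VA\oplus V'$, where $V'$ is the kernel of $j$ on $VC$. There are lattices $N,N'\subseteq V'$ with $N'\subseteq TC$ such that, for every tensor construction $H$ over $\cat A$, every Tate vector in $H(TC)$ lies in both
\[
H(TA\oplus N)\qquad\text{and}\qquad H(\theta^{-1}(TA')\oplus N').
\]
\end{Prop}

\begin{proof}
Let $G=\ker\theta$ and $L'=\theta^{-1}(TA')\subseteq VA$, so that $G(\bar k_0)=L'/TA$. Let $B$ be the product of $A$, all members of $\cat A$, and some elliptic curve. Take $Y$, $\iota$, $T^\pm$ and $\chi$ from Proposition~\ref{prop:supply}, and put
\[
C\coloneqq(A\times Y)/\{(x,\iota x)\mid x\in G\},\qquad i(x)=[x,0],\qquad j[x,y]=\theta(x).
\]
Since $\iota$ is injective, $i$ is a closed immersion. We have $V'=VY$ and
\[
TC=\{(x,y)\in L'\oplus VY\mid y\equiv\iota(x)\bmod TY\}.
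\]
Grade $VC$ by placing $V^-$, $VA$, $V^+$ in degrees $-1$, $0$, $1$.

We claim that every Tate vector $h\in H(VC)$ has degree zero. We may assume that an open subgroup $\Gamma'$ acts on $h$ through the $n$th power of the cyclotomic character. This character is the determinant $\delta$ of the Tate module of the elliptic factor of $B$. The identity $\gamma h=\delta(\gamma)^nh$ extends from $\Gamma'$ to its Zariski closure, and $\delta(\chi(s))=1$. Hence $\chi(s)h=h$ for all $s$, which is the claim.

By Lemma~\ref{lem:degeneration}, it now suffices to obtain $TC$ from each of two graded lattices of the stated form by an automorphism as in that lemma. By Proposition~\ref{prop:supply}(1), the map $\iota\colon L'\to VY/TY$ lifts to a linear map $\phi\colon L'\to V^+$. Then
\[
TC=u(L'\oplus TY),\qquad u(x,y)=(x,y+\phi x),
\]
and $u-1$ raises degrees. So we may take $N'=TY$, which is contained in $TC$.

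This description also shows that $TC=T^0\oplus T^-$, where $T^0=TC\cap(VA\oplus V^+)$. Let $N^+$ be the image of the projection $T^0\to V^+$. Its kernel is $TA$, because $\iota$ is injective. Choose a section $y\mapsto(\psi y,y)$ of $T^0\to N^+$. Then
\[
TC=u'(TA\oplus N^+\oplus T^-),\qquad u'(x,y^+,y^-)=(x+\psi y^+,y^+,y^-),
\]
and $u'-1$ lowers degrees. So we may take $N=N^+\oplus T^-$.
\end{proof}

The next proposition factors a homomorphism $g$ in such a way that, as far as Tate vectors can tell, each factor is a multiple of $g$ modulo $p$.

\begin{Prop}\label{prop:factor}
Let $\cat A$ be a finite set of abelian varieties and $g\colon A\to B$ a homomorphism. There are a factorization
\[
g\colon A\xrightarrow{\ a\ }C\xrightarrow{\ b\ }B,
\]
lattices $L_a,L_b\subseteq VC$, and $\Gamma$-equivariant linear maps $\sigma\colon VB\to VC$ and $\rho\colon VC\to VA$ such that:
\begin{enumerate}
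\item for every tensor construction $H$ over $\cat A$, every Tate vector in $H(TC)$ lies in $H(L_a)$ and in $H(L_b)$;
\item $\sigma(TB)\subseteq L_a$ and $(a-\sigma g)(TA)\subseteq pL_a$;
\item $\rho(L_b)\subseteq TA$ and $(b-g\rho)(L_b)\subseteq pTB$.
\end{enumerate}
\end{Prop}

\begin{proof}
Consider the isogeny
\[
\theta\colon A\times B\to A\times B,\qquad\theta(x,y)=(px,\ gx+py).
\]
On its kernel we have $px=0$ and $p^2y=-g(px)=0$. So Proposition~\ref{prop:isogeny} applies and gives $\theta=j\circ i$. Put $a(x)=i(x,0)$ and $b=\mathrm{pr}_B\circ j$. In terms of $VC=VA\oplus VB\oplus V'$, this reads
\[
a(x)=(x,0,0),\qquad b(x,y,z)=gx+py,
\]
and $ba=g$. Define
\begin{align*}
L_a&=\theta^{-1}(TA\oplus TB)\oplus N', & \sigma(y)&=(0,y/p,0),\\
L_b&=TA\oplus TB\oplus N, & \rho(x,y,z)&=x.
\end{align*}
Statement (1) is the conclusion of Proposition~\ref{prop:isogeny}. Statement (2) holds because $\theta(0,y/p)=(0,y)$ and $\theta(x,-gx/p)=(px,0)$. Statement (3) holds because $(b-g\rho)(x,y,z)=py$.
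\end{proof}

\begin{Cons}\label{cons:diamond}
Let $A_0$ be an elliptic curve. Apply Proposition~\ref{prop:isogeny} to multiplication by $p$ on $A_0$, with $\cat A=\{A_0\}$. Write $A_1$ for the resulting abelian variety $C$, and let
\[
f_\varnothing\colon A_0\longrightarrow A_1
\]
be the closed immersion $i$. It is injective on $p$-torsion, so
\begin{equation}\label{eq:root}
f_\varnothing\notin p\Hom(TA_0,TA_1).
\end{equation}
Now list the pairs $(w,i)\in W\times\{1,2\}$ in order of non-decreasing length of $w$. At stage $(w,i)$, apply Proposition~\ref{prop:factor} to $g=f_w$, taking for $\cat A$ the set consisting of $A_0$, $A_1$, and the middle objects from all earlier stages. Put $C_{w,i}=C$, $f_{wa_i}=a$ and $f_{wb_i}=b$. This defines a diamond system $(f_w)$ of abelian varieties over $k_0$.
\end{Cons}

\subsection{Divisibility}

\begin{Not}
For a lattice $L$, put $\Ext L=\bigoplus_{n\geq1}\Lambda^nL$. Thus $\Ext TA$ is the reduced $p$-adic homology of $A$, naturally in $A$. The functor $\Ext$ is not additive, but it preserves congruences modulo $p$ between linear maps. If $f_w$ has source $A$ and target $B$, we write
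\[
P_w\coloneqq\Hom(\Ext TA,\Ext TB),
\]
so that $\Ext f_w\in P_w$.
\end{Not}

\begin{Prop}\label{prop:divisible}
Let $(u,u')$ be a compatible pair of words, and let
\[
h\colon P_u\otimes P_{u'}\longrightarrow\Hom(TA_0,TA_1)
\]
be a Tate map. Then $h(\Ext f_u\otimes\Ext f_{u'})\in p\Hom(TA_0,TA_1)$.
\end{Prop}

\begin{proof}
We regard $h$ as a map of $\bbQ_p$-vector spaces, so that the element in question does not depend on any choice of lattices. We argue by induction on the sum of the lengths of $u$ and $u'$.

Suppose first that $u=u'=\varnothing$. Let $L=p^{-1}TA_0\oplus N'\subseteq VA_1$ be the second lattice of Proposition~\ref{prop:isogeny}. By that proposition, $h$ remains integral when $TA_1$ is replaced by $L$ in all three places where it occurs. Since $f_\varnothing(TA_0)\subseteq pL$, we have $\Ext f_\varnothing\in p\Hom(\Ext TA_0,\Ext L)$. Hence $h(\Ext f_\varnothing\otimes\Ext f_\varnothing)$ maps $TA_0$ into
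\[
p^2L=pTA_0\oplus p^2N'\subseteq pTA_1.
\]

Now suppose that at least one of the words is non-empty. Let $(w,i)$ be the latest stage for which $u$ or $u'$ equals $wa_i$ or $wb_i$. By compatibility, only one of the two words $wa_i$ and $wb_i$ occurs in the pair $(u,u')$, though it may occur twice. Call that word $v$. Write $g=f_w\colon A\to B$, and use the notation of Proposition~\ref{prop:factor} for stage $(w,i)$. The lattice $TC$ enters into $h$ only through the factors $P_v$, and all other Tate modules involved belong to members of the set $\cat A$ used at this stage. So $h$ is a Tate vector in $H(TC)$ for a tensor construction $H$ over $\cat A$. Define a lattice $P'_v\subseteq P_v\otimes\bbQ_p$ and a map $\kappa\colon P_w\to P_v'$ by
\begin{align*}
P'_v&=\Hom(\Ext TA,\Ext L_a), & \kappa(\xi)&=\Ext\sigma\circ\xi & &\text{if }v=wa_i,\\
P'_v&=\Hom(\Ext L_b,\Ext TB), & \kappa(\xi)&=\xi\circ\Ext\rho & &\text{if }v=wb_i.
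\end{align*}
By Proposition~\ref{prop:factor}(1), $h$ still takes values in $\Hom(TA_0,TA_1)$ when every factor $P_v$ of its source is replaced by $P_v'$. By parts (2) and (3) of that proposition, $\kappa$ does map $P_w$ into $P'_v$, and
\begin{equation}\label{eq:congruence}
\Ext f_v\equiv\kappa(\Ext f_w)\pmod{pP'_v}.
\end{equation}

Let $(t,t')$ be obtained from $(u,u')$ by replacing each occurrence of $v$ by $w$. This is a compatible pair of smaller total length. Let
\[
h'\colon P_t\otimes P_{t'}\longrightarrow\Hom(TA_0,TA_1)
\]
be obtained from $h$ by precomposing with $\kappa$ in the affected factors. It is a Tate map, because $\kappa\otimes\bbQ_p$ is $\Gamma$-equivariant. By \eqref{eq:congruence},
\[
h(\Ext f_u\otimes\Ext f_{u'})\equiv h'(\Ext f_t\otimes\Ext f_{t'})\pmod{p\Hom(TA_0,TA_1)},
\]
and the right-hand side is divisible by $p$ by induction.
\end{proof}

\begin{Def}
Let $\cat C$ be a rigid additive tensor category, and let $M$ be a functor, not necessarily additive, from abelian varieties to $\cat C$. A \emph{Tate realization} of $M$ is an additive symmetric monoidal functor $R$ from $\cat C$ to $\bbZ/2$-graded $\bbF_p$-vector spaces, together with a natural isomorphism $RM(A)\cong(\Ext TA)/p$. We require that $R$ send every morphism between tensor products of objects $M(A)$ and their duals to the reduction modulo $p$ of a Tate map.
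\end{Def}

\begin{Cor}\label{cor:nondegenerate}
If $M$ admits a Tate realization, then the diamond system $(Mf_w)$ in $\cat C$ is non-degenerate.
\end{Cor}

\begin{proof}
For a morphism $f\colon c\to d$ in $\cat C$, write $\hat f\colon\unit\to c^\vee\otimes d$ for its adjoint. Suppose that $f'\colon c'\to d'$ has the form $\beta\circ(f\otimes Z)\circ\alpha$. Then $\hat f'=\gamma\circ\hat f$, where $\gamma\colon c^\vee\otimes d\to(c')^\vee\otimes d'$ is adjoint to
\[
c^\vee\otimes d\otimes c'\xrightarrow{\ \alpha\ }c^\vee\otimes d\otimes c\otimes Z\xrightarrow{\ \mathrm{ev}\ }d\otimes Z\xrightarrow{\ \beta\ }d'.
\]
Note that $Z$ occurs neither in the source nor in the target of $\gamma$.

If the system were degenerate, we would therefore have a finite sum
\[
\widehat{Mf_\varnothing}=\sum_n\gamma_n\circ\bigl(\widehat{Mf_{u_n}}\otimes\widehat{Mf_{u'_n}}\bigr),
\]
where the pairs $(u_n,u_n')$ are parallel and the $\gamma_n$ are morphisms between tensor products of objects $M(A)$ and their duals. Applying $R$ gives Tate maps $h_n\colon P_{u_n}\otimes P_{u_n'}\to P_\varnothing$ with
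\[
\Ext f_\varnothing\equiv\sum_nh_n(\Ext f_{u_n}\otimes\Ext f_{u'_n})\pmod{pP_\varnothing}.
\]
Project to the summand $\Hom(TA_0,TA_1)$ of $P_\varnothing$. By Proposition~\ref{prop:divisible}, every term on the right becomes divisible by $p$. This contradicts \eqref{eq:root}.
\end{proof}

\subsection{Motives}
Let $k$ be a field with prime field $k_0$ and exponential characteristic $e$. We use the following known results.
\begin{enumerate}
\item[(M1)] The category $\SH(k)[1/e]$ is a big tt-category. This is due to Riou for perfect fields; see \cite[Theorem~3.2.1]{EK} for the general case. Consequently, the modules over any $\mathbb E_\infty$-algebra in it form a big tt-category.
\item[(M2)] If $e$ is invertible in the coefficient ring $\Lambda$, then $\DM(k;\Lambda)$ is the category of modules over the motivic Eilenberg--MacLane spectrum $H\Lambda$ \cite[Theorem~3.1]{CD}.
\item[(M3)] For $\Omega\supseteq k_0$ algebraically closed, the category $\Chow(\Omega;\bbF_p)$ of Chow motives embeds as a weight heart in $\DM(\Omega;\bbF_p)$. See \cite{Voe,Bon10} in characteristic zero and \cite[Theorem~2.2.1 and Section~3.1]{Bon11} in positive characteristic.
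\end{enumerate}
For an abelian variety $A$ over $k_0$, let $\widetilde M(A)\in\Chow(\Omega;\bbF_p)$ be the reduced motive of $A_\Omega$, pointed at the origin.

\begin{Prop}\label{prop:chow}
For every algebraically closed field $\Omega\supseteq k_0$, the diamond system $(\widetilde Mf_w)$ in $\Chow(\Omega;\bbF_p)$ is non-degenerate.
\end{Prop}

\begin{proof}
By Corollary~\ref{cor:nondegenerate}, it is enough to check that mod $p$ \'etale homology is a Tate realization. It is symmetric monoidal, and it sends $\widetilde M(A)$ to $(\Ext TA)/p$. A morphism between tensor products of such motives and their duals is represented by an algebraic cycle with integer coefficients on $Q_\Omega$, where $Q$ is a product of abelian varieties over $k_0$. The $p$-adic cohomology of $Q$ is torsion-free. Under the K\"unneth and Poincar\'e duality isomorphisms, the realization of the morphism is the reduction of the cycle class in
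\[
H^{2n}(Q_\Omega;\bbZ_p(n))\cong H^{2n}(Q_{\bar k_0};\bbZ_p(n)),
\]
where $n$ is the codimension. The cycle is defined over a finitely generated subfield $K\subseteq\Omega$, and $\operatorname{Aut}(\Omega/K)$ has open image in $\Gamma$. So the class is fixed by an open subgroup of $\Gamma$, and it defines a Tate map.
\end{proof}

The first three cases of Theorem~\ref{main:A} are contained in the following statement.

\begin{Thm}\label{thm:motivic}
Let $k$ be a field of exponential characteristic $e$, and let $p\neq e$ be a prime. Let $E$ be an $\mathbb E_\infty$-algebra in $\SH(k)[1/e]$ which admits an $\mathbb E_\infty$-map to $H\bbF_p$. Then $\Sm(\Mod_E(\SH(k)))$ is not spatial. In particular, the smashing frames of $\SH(k)[1/e]$, $\SH(k)_{(p)}$, $\DM(k;\bbZ[1/e])$ and $\DM(k;\bbF_p)$ are not spatial.
\end{Thm}

\begin{proof}
Let $\Omega$ be an algebraic closure of $k$. Extension of the coefficients and of the base field gives a geometric functor
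\[
F\colon\Mod_E(\SH(k))\longrightarrow\DM(\Omega;\bbF_p).
\]
The assignment $A\mapsto E\otimes\Sigma^\infty(A_k,0)$ is a functor from abelian varieties over $k_0$ to compact $E$-modules, and its composite with $F$ is $\widetilde M$. Apply it to the diamond system of Construction~\ref{cons:diamond}. By (M3) and Proposition~\ref{prop:chow}, the hypotheses of Theorem~\ref{thm:criterion} are satisfied.
\end{proof}

Together with Lemma~\ref{lem:inseparable}, this yields:

\begin{Cor}\label{cor:telescope}
Each of the categories in Theorem~\ref{thm:motivic} has a family of $2^{\aleph_0}$ smashing ideals with the same compact objects. At most one member of such a family is generated by compact objects, so the telescope conjecture fails.
\end{Cor}

\subsection{Localizing motives}
Let $U$ be the universal finitary localizing invariant of small stable $\infty$-categories, with target $\Mot$. We use three facts about it \cite{BGT13,BGT14,Efi}. The functor $U$ is symmetric monoidal, the unit of $\Mot$ is compact, and the mapping spectrum from the unit to $U(\cat D)$ is the non-connective $K$-theory of $\cat D$. The next result completes the proof of Theorem~\ref{main:A}.

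\begin{Thm}\label{thm:mot}
The frame $\Sm(\Mot)$ is not spatial.
\end{Thm}

\begin{proof}
We take $k_0=\bbQ$ and any prime $p$. Since $\Perf(\bbQ)$ is an idempotent algebra in small idempotent-complete stable $\infty$-categories, $U(\Perf(\bbQ))$ is an idempotent algebra in $\Mot$. Let $\cat M$ be its category of modules. Then $\Sm(\cat M)$ is an interval in $\Sm(\Mot)$, and the unit of $\cat M$ is compact.

For an abelian variety $A$, write $U(A)=U(\Perf(A))\in\cat M$. The $\bbQ$-linear category $\Perf(A)$ is self-dual, and $\Perf(A)\otimes\Perf(B)\simeq\Perf(A\times B)$. So $U(A)$ is a dualizable, hence compact, object of $\cat M$, and
\[
\Hom(U(A),\Sigma^nU(B))\cong K_{-n}(A\times B).
\]
This group vanishes for $n>0$, because $A\times B$ is regular. For $n=0$, composition is the convolution of $K_0$-classes. Let $\cat C$ consist of the summands of finite sums of objects $U(A)$, and let $\cat T\subseteq\cat M$ be the localizing subcategory generated by $\cat C$. Then $\cat T$ is a big tt-category with weight heart $\cat C$. Its inclusion into $\cat M$ is fully faithful, symmetric monoidal, and colimit-preserving, so $\Sm(\cat T)$ is a subframe of $\Sm(\cat M)$. It thus suffices to show that $\Sm(\cat T)$ is not spatial.

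Pushforward makes $U(A)$ covariantly functorial in $A$. Let $M(A)\in\cat C$ be the cofibre of the split monomorphism $\unit\to U(A)$ given by the origin. By Theorem~\ref{thm:criterion} with $F=\id$, and Corollary~\ref{cor:nondegenerate}, we only need a Tate realization of $M$.

The Chern character of a vector bundle on a compact torus is an integral cohomology class. Hence $\xi\in K_0(A\times B)$ defines, through the correspondence $\operatorname{ch}(\xi)$, an even map
\[
H_*(A(\bbC);\bbZ)\longrightarrow H_*(B(\bbC);\bbZ).
\]
Abelian varieties have trivial Todd class. By Grothendieck--Riemann--Roch, this assignment therefore respects composition, and it sends the pushforward along a homomorphism to the induced map on homology. By the K\"unneth formula it is symmetric monoidal. Reducing modulo $p$ gives a functor $R$ on $\cat C$ with $RM(A)\cong(\Ext TA)/p$. Finally, the comparison isomorphism with \'etale cohomology takes the component $\operatorname{ch}_n(\xi)$ to a $\Gamma$-invariant class in $H^{2n}((A\times B)_{\bar\bbQ};\bbQ_p(n))$. So $\operatorname{ch}(\xi)$ defines a Tate map, and $R$ is a Tate realization.
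\end{proof}

\begin{Rem}
Every abelian variety in Construction~\ref{cons:diamond} is geometrically isogenous to a product of elliptic curves. The failure of spatiality thus comes from the lattices inside some of the best understood rational motives, and no conjecture on algebraic cycles is involved. For the same reason, the method says nothing about $\DM(k;\bbQ)$. It also leaves open the case of the category of spectra, where the weight structure has only the finite wedges of copies of the sphere spectrum in its heart.
\end{Rem}

\end{document}
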